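\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Transverse instability of solitary water waves]{On the transverse instability of solitary gravity water waves before the energy maximum}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Small line solitary waves of the three-dimensional gravity water wave problem are transversely stable. Kataoka and Tsutahara predicted, by formal asymptotics and numerics, that this stability is lost before the energy reaches its first maximum along the family of solitary waves. We prove the prediction, with no numerical input, through two results: (i) a nondegenerate solitary wave of any amplitude is spectrally unstable at all small transverse wave numbers if its circulation has negative derivative with respect to the speed, and (ii) the family issuing from the small waves stays nondegenerate past the first critical point of the energy, and the circulation starts to decrease strictly before that point.
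\end{abstract}

\maketitle

\section{Introduction}

The system
\begin{equation}
\label{ww}
\zeta_t = G[\zeta]\varphi, \qquad
\varphi_t = -\zeta - \frac12 |\nabla \varphi|^2 + \frac{(G[\zeta]\varphi + \nabla \zeta \cdot \nabla \varphi)^2}{2(1+|\nabla \zeta|^2)},
\end{equation}
called {\em the gravity water wave equations}, governs the irrotational motion of an ideal fluid in the region $-1<z<\zeta(x,y,t)$. Gravity and depth are scaled to one, and there is no surface tension. The function $\varphi$ is the velocity potential at the surface, and $G[\zeta]$ is the Dirichlet--Neumann operator. Line solitary waves are solutions that depend only on $x-ct$ and whose surface decays at infinity. They were constructed for $c$ slightly above $1$ in \cite{Beale,FH}, and up to the wave of greatest height in \cite{AT}. Computations show that the mass, energy and speed all attain their maxima before the highest wave \cite{LHF}. Plotnikov \cite{Plotnikov} proved that the family contains turning points or bifurcation points, and Kozlov \cite{Kozlov} proved that the first of them has crossing number one.

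We recall what is known about stability. For {\em longitudinal} perturbations, which do not depend on $y$, Pego and Sun \cite{PS} proved the linear stability of small waves. Tanaka \cite{Tanaka} found numerically that stability is lost at the first maximum of the energy, where the amplitude is $0.781$. Lin \cite{Lin} proved instability between the maxima of the energy and of the speed under two numerically supported hypotheses: there are no secondary bifurcations, and the first of these maxima precedes the second.

For {\em transverse} perturbations, instability has been proved in the presence of surface tension \cite{GSW,RT}. Without surface tension the long-wave model is the KP-II equation, whose line solitons are stable, and Rousset and Sun \cite{RS} proved the transverse linear stability of small solitary waves of \eqref{ww}. For finite amplitudes, Bridges \cite{Bridges} studied the leading order in the transverse wave number. Kataoka and Tsutahara \cite{KT} carried a formal expansion to the next order and evaluated it on numerically computed waves. They concluded that waves of amplitude above $0.713$ are transversely unstable, well before the energy maximum. Kataoka extended the asymptotic analysis to interfacial waves \cite{K08} and computed the unstable modes \cite{K10}. We know of no proof of this prediction. Besides a justification of the expansion, a proof requires the sign of a coefficient on waves that are neither explicit nor close to any limiting regime.

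{\em This paper proves that solitary waves of \eqref{ww} become transversely unstable strictly before the first critical point of the energy.} The quantity that decides the matter is the circulation $C=\varphi(+\infty)-\varphi(-\infty)$. We show the following.
\begin{itemize}
\item For every nondegenerate solitary wave with $dC/dc<0$, the zero eigenvalue due to translations produces unstable eigenvalues at all small transverse wave numbers. If $dC/dc>0$ and the wave has Morse index one, it splits into two stable resonances.
\item The small waves continue to an analytic curve of nondegenerate waves of Morse index one. The energy has a critical point on this curve, and $dC/dc$ becomes negative before the first such point.
\end{itemize}
The longitudinal stability of these waves is known only numerically. We neither use it nor prove it.

The method is that of Geyer, Liu and Pelinovsky \cite{GLP}, who treated a two-dimensional Camassa--Holm equation. An exponential weight, as in \cite{PW}, isolates the zero eigenvalue. Its splitting is computed to second order, and the result is expressed through derivatives of conserved quantities with respect to the speed. For small water waves the two resonances were constructed in \cite{RS}. In \cite{GLP} the sign of the second-order term is read from explicit integrals. Here it is obtained from integral identities, from the Morse index of Plotnikov's operator, and from a nodal argument modelled on that of Frank and Lenzmann \cite{FL}.

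Section \ref{sec-2} sets up the problem and states the two theorems, which are proved in Sections \ref{sec-3} and \ref{sec-4}. Section \ref{sec-5} lists what remains open.

\section{Solitary water waves}
\label{sec-2}

Let $S=\{\omega=\xi+i\sigma : -1<\sigma<0\}$, with top $\sigma=0$ and bottom $\sigma=-1$. A function on $\overline S$ and its trace on the top are denoted by the same letter. Integrals without limits are taken over $\xi\in\R$, and $\langle\cdot,\cdot\rangle$ is the bilinear $L^2$ pairing. A prime always means $d/dc$. Put $D=-i\partial_\xi$ and $N=D\coth D$.

Call $F$ {\em admissible} if it is holomorphic in $S$, continuous and polynomially bounded on $\overline S$, and real on the bottom. If $F$ is admissible and $r=\im F\in H^1(\R)$ on the top, then the Phragm\'en--Lindel\"of principle and the Cauchy--Riemann equations give
\begin{equation}
\label{CR}
\partial_\xi \re F = Nr, \qquad \int r=\int Nr = \re F\Big|_{-\infty}^{+\infty},
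\end{equation}
where the second relation requires exponential decay of $r$ and $r_\xi$.

For a real even $w\in H^2(\R)$, let $Z=X+iY$ be determined by the conditions that $Z-\omega$ is admissible, $Y=w$ on the top, and $X$ is odd in $\xi$. Then $Z_\xi=1+Nw+iw_\xi$ on the top.

\begin{definition}
A solitary wave is a pair $(w,c)$, with $c>1$ and $0\neq w\in H^2_{\rm even}(\R)$, such that $X_\xi>0$ and
\begin{equation}
\label{bernoulli}
(c^2-2w)|Z_\xi|^2=c^2 \quad \text{on the top}.
\end{equation}
\end{definition}

By the maximum principle, $X_\xi>0$ on $\overline S$. Thus $Z$ maps $S$ conformally onto the fluid domain, whose surface is given by $\zeta(X(\xi))=w(\xi)$ and carries the potential $\varphi=c(X-\xi)$. Equation \eqref{bernoulli} is Bernoulli's law. It can also be written as
\begin{equation}
\label{fixed}
2(c^2N-1)w=4wNw-(c^2-2w)\left[(Nw)^2+w_\xi^2\right].
\end{equation}
With $(u,v)$ the horizontal and vertical velocity, we set on $\overline S$
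$$
Z_\xi=e^{\tau+i\theta}, \qquad J=|Z_\xi|^2, \qquad q=\frac{c}{Z_\xi}=d+iv, \qquad d=c-u,
$$
where $|\theta|<\pi/2$. On the top we set
$$
j=\frac Jc, \qquad g=cj-1=\frac{2jw}{c}=\frac{2w}{c^2-2w}, \qquad a=\frac{j-v_\xi}{d}, \qquad A=N-a.
$$
Note that $jq=\overline{Z_\xi}$, that is, $jd=X_\xi$ and $jv=-w_\xi$. The self-adjoint operator $A$, with domain $H^1(\R)$, is the one introduced by Plotnikov \cite{Plotnikov}.

Let $H^m_\mu=\{f : e^{\mu\xi}f\in H^m(\R)\}$ and $L^2_\mu=H^0_\mu$, and define $L^2_\mu(S)$ with the same weight. For a wave of speed $c$ we fix
$$
0<\nu<\arccos(1/c), \qquad \cX=\bigcap_{m\ge0}\left(H^m_\nu\cap H^m_{-\nu}\right).
$$

\begin{lemma}
\label{lem-decay}
Let $b\in L^\infty(\R)$ tend to $c^{-2}$ at infinity and let $|\mu|\le\nu$. Then $N-b:H^1_\mu\to L^2_\mu$ is Fredholm of index zero. If $r\in H^1_\mu$ and $(N-b)r\in L^2_\nu\cap L^2_{-\nu}$, then $r\in H^1_\nu\cap H^1_{-\nu}$.
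\end{lemma}

\begin{proof}
The operator $N:H^1_\mu\to L^2_\mu$ is invertible. Its inverse is convolution with the positive function $\pi^{-1}\log\coth(\pi|\xi|/4)$, so its norm on $L^2_\mu$ is $\mu^{-1}\tan\mu\le\sec^2\nu$. Write $b=b_1+b_2$, with $b_1$ compactly supported and $\|b_2\|_\infty<\cos^2\nu$. Then $N-b_2$ is inverted by a Neumann series that does not depend on $\mu$, and multiplication by $b_1$ is compact. The last claim follows from $r=(N-b_2)^{-1}[(N-b)r+b_1r]$.
\end{proof}

\begin{lemma}
\label{lem-wave}
Let $(w,c)$ be a solitary wave.
\begin{itemize}
\item[(a)] The functions $\tau$, $\theta$, $w$, $u$, $v$, $g$, $a-c^{-2}$ belong to $\cX$, and $Z_\xi-1=\cO(e^{-\nu|\xi|})$ in $S$. On the top,
\begin{equation}
\label{a-id}
aq=j+iq_\xi, \qquad a=c^{-2}e^{3\tau}\cos\theta+\theta_\xi, \qquad N\theta=\tau_\xi=c^{-2}e^{3\tau}\sin\theta .
\end{equation}
\item[(b)] If $W$ is admissible and $r=\im(qW)$ is the sum of a constant and an $H^1$ function, then, with the convention $N1=1$,
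\begin{equation}
\label{plotnikov}
Ar=\re(qW_\xi)-j\im W .
\end{equation}
In particular, $Av=0$.
\item[(c)] If $\ker A={\rm span}(v)$, then the solitary waves near $(w,c)$ form a curve parametrized by $c$, analytic with values in $H^2\cap L^1$. The function $r_c=\im(q\,\partial_cZ)$ is even, belongs to $\cX$, and satisfies $Ar_c=-g$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Since $|q|^2=c^2-2w$, we have $\im[(j+iq_\xi)\bar q]=w_\xi+\frac12(|q|^2)_\xi=0$. Hence $j+iq_\xi$ is a real multiple of $q$, and the real parts show that the factor is $a$. Dividing by $q$, separating real and imaginary parts, and applying \eqref{CR} to $\log Z_\xi$, we get the rest of \eqref{a-id}. Lemma \ref{lem-decay} with $b=c^{-2}e^{3\tau}\theta^{-1}\sin\theta$ gives $\theta\in H^1_\nu\cap H^1_{-\nu}$. Iterating the last relation in \eqref{a-id} gives $\tau,\theta\in\cX$, and the other claims follow.

(b) Apply \eqref{CR} to $qW$ minus a real multiple of $\omega+i$. This gives $Nr=\re(qW_\xi)+\im(iq_\xi W)$, and $iq_\xi=aq-j$. The choice $W=1$ gives $Av=0$.

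(c) The map $\mathcal B(w,c)=\frac12|q|^2+w-\frac12c^2$ is analytic near the wave, from $H^2_{\rm even}\times\R$ to $H^1_{\rm even}$. Given $\dot w\in H^2_{\rm even}$, let $W$ be the admissible function with $\im W=\dot w$ on the top and $\re W$ odd. Put $\Pi\dot w=\im(qW)=d\dot w+v\re W$. As $v\in\cX$, the operator $\Pi$ is bounded on $H^2_{\rm even}$, and the same construction with $1/q$ gives its inverse. By \eqref{plotnikov} and $j|q|^2=c$,
$$
j\,\partial_w\mathcal B\,\dot w=j\dot w-\re(qW_\xi)=-A\Pi\dot w, \qquad j\,\partial_c\mathcal B=-g.
$$
Since $v$ is odd, $A:H^2_{\rm even}\to H^1_{\rm even}$ is invertible. The implicit function theorem gives the curve and the equation $Ar_c=-g$. Lemma \ref{lem-decay} and this equation give $r_c\in\cX$. Finally, the right side of \eqref{fixed} is analytic with values in $L^1$, and $(c^2N-1)^{-1}=\sum_{n\ge1}(c^2N)^{-n}$ is bounded on $L^1$.
\end{proof}

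We call the wave {\em nondegenerate} if $\ker A={\rm span}(v)$. The essential spectrum of $A$ is $[1-c^{-2},\infty)$. The number $n(A)$ of negative eigenvalues, counted with multiplicity, is the {\em Morse index}.

The mass, circulation and momentum of the wave are
$$
M=\int wX_\xi, \qquad C=c\int w, \qquad P=c\langle Nw,w\rangle=cM-C.
$$
Its kinetic, potential and total energies are
$$
T=\frac12cP, \qquad V=\frac12\int w^2X_\xi, \qquad E=T+V.
$$
We use two classical results. By the theorem of Craig and Sternberg \cite{CS}, a solitary wave with $c>1$ has $w>0$, and $w$ is strictly decreasing on $(0,\infty)$. By Starr's identity \cite{Starr}, of which a rigorous proof can be found in \cite{Wheeler},
\begin{equation}
\label{starr}
3V=(c^2-1)M .
\end{equation}
Since $w<c^2/2$, this implies $c<2$.

We now linearize \eqref{ww} in the moving frame. Let $\dot\zeta$ and $\dot\varphi$ be the perturbations and let $\dot\phi=\dot\varphi-v\dot\zeta$. With $d$ and $v$ regarded as functions of $x$ on the surface, the linearized equations are \cite{PS,RS}
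$$
\dot\zeta_t=(d\dot\zeta)_x+G[\zeta]\dot\phi, \qquad \dot\phi_t=d\dot\phi_x-(1-dv_x)\dot\zeta .
$$
Substitute $(d\dot\zeta,\dot\phi)=e^{\lambda t+iky}(r,f)(\xi)$ with $x=X(\xi)$, and put $\kappa=k^2$. This gives the spectral problem
\begin{equation}
\label{spectral}
\cK(\lambda,\kappa)\begin{pmatrix} r\\ f\end{pmatrix}
:=\begin{pmatrix} ar-f_\xi+\lambda jf\\ r_\xi+G_\kappa f-\lambda jr\end{pmatrix}=0 .
\end{equation}
Here $G_\kappa f=\Phi_\sigma|_{\sigma=0}$, where
\begin{equation}
\label{Phi}
\Delta\Phi=\kappa J\Phi \ \text{ in } S, \qquad \Phi|_{\sigma=0}=f, \qquad \Phi_\sigma|_{\sigma=-1}=0.
\end{equation}
For small $\kappa$, the operator $G_\kappa$ also acts in the weighted spaces, see \eqref{G-formula}.

\begin{definition}
A number $\lambda$ is an eigenvalue in $H^1_\mu$ at the wave number $k\in\R$ if \eqref{spectral} has a nonzero solution $(r,f)\in H^1_\mu\times H^1_\mu$. The wave is transversely unstable at $k\ne0$ if there is an eigenvalue with $\re\lambda>0$ in the unweighted space $H^1$.
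\end{definition}

{\em The first theorem describes the eigenvalues near the origin for waves of any amplitude, and ties the sign of their real part to the circulation.}

\begin{theorem}
\label{thm-splitting}
Let $(w,c)$ be a nondegenerate solitary wave. There are $\delta,k_0>0$ such that the eigenvalues in $H^1_\nu$ with $|\lambda|<\delta$ are as follows. For $k=0$ the only one is $\lambda=0$. For $0<|k|<k_0$ and $E'\neq0$ there are two,
\begin{equation}
\label{expansion}
\lambda_\pm(k)=\pm\sqrt{-\frac{cE}{E'}}\;k-\frac{c^2\,C'\,(ME'-EM')}{2(E')^2}\,k^2+\cO(k^3).
\end{equation}
For $0<|k|<k_0$ and $E'=0$ we have $M'C'>0$, and there are three,
\begin{equation}
\label{cubic}
\lambda(k)=\varsigma\left(\frac{Ek^2}{M'C'}\right)^{1/3}+\cO(|k|^{4/3}), \qquad \varsigma^3=-1.
\end{equation}
Moreover, the following holds for every $0<|k|<k_0$.
\begin{itemize}
\item If $C'<0$, then the wave is transversely unstable at $k$.
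\item If $C'>0$ and $n(A)=1$, then $E'>0$, $\re\lambda_\pm(k)<0$, and there is no eigenvalue in $H^1$ with $|\lambda|<\delta$ and $\re\lambda>0$.
\end{itemize}
\end{theorem}

\begin{remark}
An expansion to the order of \eqref{expansion} was found formally in \cite{KT}. Theorem \ref{thm-splitting} justifies it, shows that the growing modes have finite energy, and reduces the sign of the second coefficient to that of $C'$.
\end{remark}

{\em The second theorem shows that both cases occur on the family issuing from the small waves, and that the instability precedes the energy maximum.}

\begin{theorem}
\label{thm-branch}
The small-amplitude solitary waves extend to an analytic curve $(1,c_*)\ni c\mapsto w$ of nondegenerate solitary waves with $n(A)=1$. On this curve, $C'$ and $E'$ are positive near $c=1$ and tend to $-\infty$ as $c\to c_*$. Let $c_E\in(1,c_*)$ be the first zero of $E'$. Then there is $c_C\in(1,c_E)$ such that $C'(c_C)=0$ and
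$$
C'<0<E' \quad \text{on } (c_C,c_E).
$$
Every wave with $c\in(c_C,c_E]$ is transversely unstable at all sufficiently small $k\neq0$. For $c<c_E$ the two small eigenvalues are nonreal and complex conjugate, with positive real part of order $k^2$. For $c=c_E$ the growth rate is of order $|k|^{2/3}$.
\end{theorem}

\begin{remark}
The unstable eigenvalues tend to zero with $k$, so they are not perturbations of a longitudinal instability. By analyticity, $C'$ has finitely many zeros in $(1,c_*)$. At every other speed in this interval, the eigenvalues near the origin include an unstable one if and only if $C'<0$.
\end{remark}

\section{Proof of Theorem \ref{thm-splitting}}
\label{sec-3}

\subsection{Preliminary results}

Put $B=T-V$ and $r_0=\im[q(Z-\omega)]$. The function $r_0$ is even and belongs to $\cX$. The next lemma connects the operator $A$ with the integrals of the wave. Relations among the integrals themselves go back to \cite{LH,Starr}.

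\begin{lemma}
\label{lem-identities}
Every solitary wave satisfies
\begin{gather}
\iint_S Ju=cM, \qquad \iint_S Ju^2=E, \label{bulk}\\
\langle g,r_0\rangle=2P, \qquad \langle Ar_0,r_0\rangle=-6B, \qquad 0<5B<E. \label{r0}
\end{gather}
In particular, $n(A)\ge1$. If the wave is nondegenerate, then
\begin{gather}
\int jr_c=M', \qquad \int(r_c+w)=C', \qquad \langle g,r_c\rangle=P'-\frac Pc, \label{rc}\\
E'=cP', \qquad B'=P, \label{EB}\\
2(c^2-1)M'=3cP'-3P-4cM, \label{Mprime}\\
2(c^2-1)C'=(c^2+2)P'-3cP-2(c^2+1)M. \label{Cprime}
\end{gather}
\end{lemma}

\begin{proof}
Let $p=\frac12c^2-z-\frac12|q|^2$ be the pressure. The flux and the flow force do not depend on $x$:
$$
\int_{-1}^{\zeta}(c-u)\,dz=c, \qquad \int_{-1}^\zeta\left[p+(c-u)^2\right]dz=c^2+\frac12 .
$$
Hence $\int_{-1}^\zeta u\,dz=c\zeta$ and $\int_{-1}^\zeta(u^2-v^2)\,dz=\zeta^2$. Integration in $x$ gives \eqref{bulk}, because $dx\,dz=J\,d\xi\,d\sigma$ and $\iint_S J(u^2+v^2)=2T$.

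We have $jr_0=wX_\xi-w_\xi(X-\xi)$. Integration by parts and \eqref{CR} give
$$
\int jr_0=M+\frac Pc, \qquad \int r_0=C, \qquad \int jwr_0=3V-\frac12\int w^2 .
$$
The first two relations give $\langle g,r_0\rangle=2P$. Since $jw=cg/2$, we get $\int jwr_0=2T$, and therefore
\begin{equation}
\label{w2}
\int w^2=6V-4T.
\end{equation}
By \eqref{plotnikov}, $Ar_0=u-jw$. Let $F=q(Z-\omega)$. The function $(c-q)F$ is admissible and decays exponentially, so $\int\im[(c-q)F]=0$ by Cauchy's theorem. As $2u=(c-q)+(c-\bar q)$, it follows that
$$
2\langle u,r_0\rangle=\int\im[(c-\bar q)F]=cC-\int(c^2-2w)w=2\int w^2 .
$$
Thus $\langle Ar_0,r_0\rangle=\int w^2-2T$. This equals $-6B$ by \eqref{w2}, and it is negative because $2T=c^2\langle Nw,w\rangle>\int w^2$. The inequality $5B<E$ is equivalent to $4T<6V$, which follows from \eqref{w2}.

Next, $jr_c=X_\xi\partial_cw-w_\xi\partial_cX$. Integration by parts gives $\int jr_c=M'$ and $\int jwr_c=V'$, while \eqref{CR} gives $\int r_c=c\int\partial_cw=C'-C/c$. Together with $P=cM-C$, this proves \eqref{rc}. It also gives $2V'=c\langle g,r_c\rangle=cP'-P$. Since $2T'=cP'+P$, we obtain \eqref{EB}. Differentiating \eqref{starr} gives \eqref{Mprime}, and \eqref{Cprime} follows from $C'=M+cM'-P'$.
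\end{proof}

The following lemma takes the place of the explicit integrals in \cite{GLP}.

\begin{lemma}
\label{lem-sign}
Let the wave be nondegenerate. If $E'\le0$, then $M'<0$ and $C'<0$. If $n(A)=1$, then
\begin{equation}
\label{Pbound}
P'\le\frac Pc+\frac{2P^2}{3B}.
\end{equation}
If $C'\le0$ or $n(A)=1$, then $ME'-EM'>0$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{EB}--\eqref{Cprime}. By \eqref{r0}, \eqref{rc} and $Ar_c=-g$, the matrix of the form $\langle A\cdot,\cdot\rangle$ on the pair $r_0,r_c$ is
$$
-\begin{pmatrix} 6B & 2P\\ 2P & P'-P/c\end{pmatrix}.
$$
If $n(A)=1$, it is not negative definite. As $B>0$, its determinant is then nonpositive, which is \eqref{Pbound}.

From \eqref{starr}, \eqref{EB} and \eqref{Mprime} we find
$$
2(c^2-1)(ME'-EM')=E(3P+4cM)-3cBP'.
$$
If $C'\le0$, then \eqref{Cprime} gives $cP'\le3P+2cM$, and the right side is positive because $0<3B<E$. If $n(A)=1$, then \eqref{Pbound} and $P<cM$ give
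$$
3cBP'\le 3BP+2cP^2=P(7T-3V)<7PE<E(3P+4cM),
$$
and the right side is again positive.
\end{proof}

\subsection{The spectral problem in weighted spaces}

Let $|\mu|\le\nu$ and $\beta_n=(n+\frac12)\pi$ for $n\geq0$. The operator
$$
\cE f=\frac{\cosh((1+\sigma)D)}{\cosh D}f
$$
solves \eqref{Phi} for $\kappa=0$. It is bounded from $L^2_\mu$ to $L^2_\mu(S)$, and for each $\sigma<0$ it is a convolution with a kernel of integral one. Its transpose $\cE^t$ is bounded from $L^2_\mu(S)$ to $L^2_\mu$. Let $\mathcal R$ be the inverse of $-\Delta$ with the Dirichlet condition on the top and the Neumann condition on the bottom. Expansion in the functions $\cos\beta_n(1+\sigma)$ shows that its norm on $L^2_\mu(S)$ is at most $(\beta_0^2-\mu^2)^{-1}$. For small $\kappa\in\C$, problem \eqref{Phi} is therefore solved by $\Phi=(1+\kappa\mathcal RJ)^{-1}\cE f$, and
\begin{equation}
\label{G-formula}
G_\kappa=D\tanh D+\kappa\,\cE^tJ(1+\kappa\mathcal RJ)^{-1}\cE .
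\end{equation}
Thus $\cK(\lambda,\kappa):(H^1_\mu)^2\to(L^2_\mu)^2$ is analytic in $(\lambda,\kappa)$, and
\begin{equation}
\label{transpose}
\langle\cK(\lambda,\kappa)U,\tilde U\rangle=\langle U,\cK(-\lambda,\kappa)\tilde U\rangle, \qquad U\in (H^1_\nu)^2,\quad \tilde U\in (H^1_{-\nu})^2.
\end{equation}

Functions in $H^1_\nu$ may grow as $\xi\to-\infty$. We show that unstable eigenfunctions do not.

\begin{lemma}
\label{lem-weight}
Let $\kappa\ge0$ be small and let $\re\lambda>0$. Then \eqref{spectral} has the same solutions in $(H^1_\nu)^2$ and in $(H^1)^2$.
\end{lemma}

\begin{proof}
Let $\cK_\infty$ be the operator obtained from $\cK$ by replacing $a,j,J$ with their limits $c^{-2},c^{-1},1$. Its symbol at the frequency $\alpha$ is
$$
\begin{pmatrix} c^{-2} & \lambda/c-i\alpha\\ i\alpha-\lambda/c & m(s)\end{pmatrix}, \qquad s=\alpha^2+\kappa, \qquad m(s)=\sqrt s\tanh\sqrt s=\sum_{n\ge0}\frac{2s}{s+\beta_n^2}.
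$$
The determinant is $c^{-2}[m(s)+(\lambda-ic\alpha)^2]$. We claim that it does not vanish when $\mu:=\im\alpha\in[0,\nu]$.

The function $\ell(z)=|z|-\re z=2(\im\sqrt z)^2$ is subadditive and positively homogeneous, and it vanishes on $[0,\infty)$. Hence $\ell(s)\le2\mu^2$. We also have
$$
\frac{s}{s+\beta_n^2}=\frac{|s|^2+\beta_n^2s}{|s+\beta_n^2|^2}, \qquad |s+\beta_n^2|\ge\beta_n^2-\mu^2 .
$$
Since $\sec^2\mu=\sum_{n\geq0}2(\beta_n^2+\mu^2)(\beta_n^2-\mu^2)^{-2}$, it follows that
$$
\ell(m(s))\le2\mu^2\sum_{n\ge0}\frac{2\beta_n^2}{(\beta_n^2-\mu^2)^2}\le2\mu^2\sec^2\mu .
$$
At a zero of the determinant we would have $\lambda=ic\alpha\pm i\sqrt{m(s)}$, and so $\re\lambda\le-\mu(c-\sec\mu)\le0$. This proves the claim. The inverse of the symbol is thus holomorphic and $\cO((1+|\alpha|)^{-1})$ in the strip $0\le\im\alpha\le\nu$. By the Paley--Wiener theorem, $\cK_\infty$ is invertible for both weights $0$ and $\nu$, and the two inverses agree on $(L^2\cap L^2_\nu)^2$.

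Let $U=(r,f)$ solve \eqref{spectral} in either space. By Lemma \ref{lem-wave}(a), the function $h=\kappa(J-1)\Phi$ lies in $L^2(S)\cap L^2_\nu(S)$. Since $(\Delta-\kappa)\Phi=h$, the Fourier transform of $G_\kappa f$ is
$$
m(s)\hat f+\int_{-1}^0\frac{\cosh((1+\sigma)\sqrt s)}{\cosh\sqrt s}\,\hat h(\alpha,\sigma)\,d\sigma .
$$
The multiplier under the integral is bounded and holomorphic in the strip, because $|\im\sqrt s|\le\nu<\pi/2$. Using also the decay of $a-c^{-2}$ and $j-c^{-1}$, we find $\cK_\infty U\in(L^2\cap L^2_\nu)^2$. Hence $U\in(H^1\cap H^1_\nu)^2$.
\end{proof}

\subsection{Splitting of the zero eigenvalue}

\begin{lemma}
\label{lem-reduction}
Let the wave be nondegenerate. There is a function $\cD(\lambda,\kappa)$, analytic near $(0,0)$ and real for real arguments, which vanishes exactly when \eqref{spectral} has a nonzero solution in $(H^1_\nu)^2$. It satisfies
\begin{equation}
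\label{D}
\cD(\lambda,\kappa)=P'\lambda^2+M'C'\lambda^3+\kappa\,(E+cMC'\lambda)+\cO\big((|\lambda|^2+|\kappa|)^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $\cK(\lambda,0)=L-\lambda\Omega$, where $\Omega(r,f)=(-jf,jr)$. The map $(r,f)\mapsto(r,\chi)$ with $\chi=r-N^{-1}f_\xi$ is an automorphism of $(H^1_{\pm\nu})^2$. Since $G_0=-\partial_\xi N^{-1}\partial_\xi$, we have
\begin{equation}
\label{triangular}
L(r,f)=(N\chi-Ar,\ \chi_\xi).
\end{equation}
The operator $\partial_\xi:H^1_\nu\to L^2_\nu$ is invertible. By Lemma \ref{lem-decay}, $L$ is therefore Fredholm of index zero on $(H^1_\nu)^2$, with a one-dimensional kernel. Applying \eqref{CR} to $u-iv$ gives $u_\xi=-Nv$, so the kernel is spanned by
$$
U_0=(-v,u)\in\cX^2 .
$$
By \eqref{transpose}, the range of $L$ is the annihilator of $U_0$.

Define generalized eigenvectors for the two opposite weights by
$$
U_\pm=(-r_c,f_\pm)\in (H^1_{\pm\nu})^2, \qquad f_\pm(\xi)=-\int_{\pm\infty}^\xi N(r_c+w).
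$$
For both of them $\chi=w$. Since $ju=g-Nw$ and $jv=-w_\xi$, relations \eqref{triangular} and \eqref{rc} give
\begin{equation}
\label{chain}
LU_\pm=(Nw-g,\ w_\xi)=\Omega U_0, \qquad f_+-f_-=C'.
\end{equation}

Let $e=(-v,0)/\|v\|_{L^2}^2$. Then $\langle e,U_0\rangle=1$, and $\langle e,U_\pm\rangle=0$ by parity. Consider the linear system
$$
\cK(\lambda,\kappa)U-\cD e=0, \qquad \langle U,e\rangle=1
$$
for $(U,\cD)\in(H^1_\nu)^2\times\C$. The operator on its left side is invertible at $(\lambda,\kappa)=(0,0)$, and hence nearby. So the system has a unique solution, which is analytic in $(\lambda,\kappa)$, and $\cK$ has a nontrivial kernel if and only if $\cD=0$.

Put $\varrho=|\lambda|^2+|\kappa|$. By \eqref{chain}, both $\cK(\lambda,\kappa)(U_0+\lambda U_+)$ and $\cK(-\lambda,\kappa)(U_0-\lambda U_-)$ are $\cO(\varrho)$, with the weights $\nu$ and $-\nu$ respectively. The first bound gives $U=U_0+\lambda U_++\cO(\varrho)$. The second bound and \eqref{transpose} then give
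$$
\cD=\langle\cK U,U_0-\lambda U_-\rangle=\langle\cK(U_0+\lambda U_+),U_0-\lambda U_-\rangle+\cO(\varrho^2).
$$
By \eqref{G-formula} and \eqref{chain}, this is
$$
\cD=-\lambda^2\langle\Omega U_+,U_0\rangle+\lambda^3\langle\Omega U_+,U_-\rangle
+\kappa\iint_SJ\,\cE(u+\lambda f_+)\,\cE(u-\lambda f_-)+\cO(\varrho^2).
$$
The first two coefficients follow from \eqref{rc} and \eqref{chain}:
\begin{align*}
-\langle\Omega U_+,U_0\rangle&=\langle U_+,\Omega U_0\rangle=\langle r_c,g-Nw\rangle+\langle N(r_c+w),w\rangle=P',\\
\langle\Omega U_+,U_-\rangle&=\int jr_c\,(f_+-f_-)=M'C'.
\end{align*}
Finally, $\cE u$ is the horizontal velocity in $S$, and $\cE f_+-\cE f_-=C'$. By \eqref{bulk}, the double integral equals $E+cMC'\lambda+\cO(\lambda^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-splitting}]
If $E'=cP'\ne0$, then $\cD(\cdot,0)$ has a double zero at the origin. If $E'=0$, then $M'C'>0$ by Lemma \ref{lem-sign}, and the zero is triple. Choose $\delta$ so that there is no other zero with $|\lambda|\le\delta$. By Rouch\'e's theorem, $\cD(\cdot,k^2)$ has two, respectively three, zeros in this disc for small $k$.

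In the first case, the analytic function
$$
k^{-2}\cD(k\Lambda,k^2)=P'\Lambda^2+E+kC'\Lambda(M'\Lambda^2+cM)+\cO(k^2)
$$
has the simple zeros $\pm\sqrt{-E/P'}$ at $k=0$. The implicit function theorem continues them as
$$
\Lambda_\pm(k)=\pm\sqrt{-E/P'}-\frac{C'(cMP'-EM')}{2(P')^2}\,k+\cO(k^2),
$$
which is \eqref{expansion}. In the second case put $t=|k|^{2/3}$. Then $t^{-3}\cD(t\Lambda,t^3)=M'C'\Lambda^3+E+\cO(t)$, which gives \eqref{cubic}.

Suppose that $C'<0$. If $E'<0$, one of the leading terms in \eqref{expansion} is positive. If $E'=0$, two of the roots \eqref{cubic} have positive real part. If $E'>0$, the first term in \eqref{expansion} is imaginary and the second is positive by Lemma \ref{lem-sign}. After decreasing $k_0$, we have in each case an eigenvalue with $\re\lambda>0$, and it is an eigenvalue in $H^1$ by Lemma \ref{lem-weight}.

Suppose that $C'>0$ and $n(A)=1$. Lemma \ref{lem-sign} gives $E'>0$ and $ME'-EM'>0$, so $\re\lambda_\pm<0$ for small $k\neq0$. Lemma \ref{lem-weight} then excludes unstable eigenvalues in $H^1$ with $|\lambda|<\delta$.
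\end{proof}

\section{Proof of Theorem \ref{thm-branch}}
\label{sec-4}

We must show that the curve of small waves reaches a critical point of the energy. It could fail to do so by developing a stagnation point, by meeting a secondary bifurcation, or by losing compactness at infinity. The condition $n(A)=1$ excludes all three.

\subsection{Preliminary results}

The growth of the Morse index near stagnation was discovered by Plotnikov \cite{Plotnikov}; see \cite{Shargorodsky} for periodic waves. We need only the following case, which we prove with conformal test functions in the manner of Weinstock \cite{Weinstock}.

\begin{lemma}
\label{lem-crest}
There is an absolute constant $K$ such that every solitary wave with $n(A)=1$ satisfies $0<\tau\le K$ and $X_\xi\ge e^{-K}$ on the top.
\end{lemma}

\begin{proof}
By \eqref{bernoulli}, $\tau$ is positive and decreasing in $|\xi|$. We first recall why $a>0$. The pressure $p=\frac12c^2-Y-\frac12|q|^2$ is superharmonic in $S$, vanishes on the top, and tends to $-\sigma$ at infinity. On the bottom, $p_\sigma=-X_\xi<0$. Hence $p>0$ in $S$, and Hopf's lemma gives on the top
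$$
0<-p_\sigma=\re[\bar q(j+iq_\xi)]=a|q|^2 .
$$
By \eqref{a-id}, $d_\xi=av\ge0$ for $\xi>0$. Thus $X_\xi=jd\ge d(0)/c=e^{-\tau(0)}$. It remains to bound $\tau(0)$, which we do by estimating $\int_0^1a\,d\xi$ from both sides.

Let $\phi$ be a real eigenfunction for the negative eigenvalue of $A$. It is even by \eqref{r0}. Fix a smooth compactly supported function $\eta:\overline S\to[0,1]$ which is even in $\xi$, vanishes on the bottom, and equals one on $[-1,1]\times\{0\}$. For $t>0$, the function $h_t=(\omega+it)/(\omega-it)$ maps the lower half-plane conformally onto the unit disc. Hence $\eta$ and $\eta h_t$ have Dirichlet integrals at most $K_0=4\pi+2\iint_S|\nabla\eta|^2$. The number
$$
\langle\eta h_t,\phi\rangle=\int\eta\phi\,\frac{\xi^2-t^2}{\xi^2+t^2}
$$
is real. It tends to $\langle\eta,\phi\rangle$ as $t\to0$ and to $-\langle\eta,\phi\rangle$ as $t\to\infty$. So the trace $\psi$ of either $\eta$ or some $\eta h_t$ is orthogonal to $\phi$. Then $\langle A\psi,\bar\psi\rangle\ge0$, and Dirichlet's principle gives
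\begin{equation}
\label{upper}
\int_0^1a\,d\xi\le\int a|\psi|^2\le\langle N\psi,\bar\psi\rangle\le K_0 .
\end{equation}

For the lower bound, integrate $(\tau+i\theta)\coth(\pi\omega/2)$ around $S$, with an indentation at $\omega=0$. The integrand is real on the bottom, and $\theta\le0$ on the top for $\xi>0$. The imaginary part therefore gives
$$
\tau(0)=\int_0^\infty|\theta|\coth\frac{\pi\xi}{2}\,d\xi\ge\frac2\pi\int_0^1\frac{|\theta|}{\xi}\,d\xi .
$$
By \eqref{a-id}, $(c^2e^{-3\tau})_\xi\le3$. Hence $c^2e^{-3\tau}\le3(\xi+\xi_1)$ for $\xi\geq0$, where $\xi_1=\frac13c^2e^{-3\tau(0)}$. Using \eqref{a-id} again and $\cos\theta\ge1-\frac2\pi|\theta|\geq 0$, we get
$$
\int_0^1a\,d\xi\ge\int_0^1\frac{1-\frac2\pi|\theta|}{3(\xi+\xi_1)}\,d\xi-\frac\pi2
\ge\frac23\tau(0)+\frac13\log\frac{3}{c^2}-\frac\pi2 .
$$
Since $c<2$, this and \eqref{upper} bound $\tau(0)$.
\end{proof}

The next proof follows the scheme of \cite{FL}: an oscillation bound for the kernel is combined with orthogonality relations that come from scaling. The simplicity of the even kernel at the first degenerate wave should be compared with \cite{Kozlov}. What we need is the transversality condition $\langle g,\rho\rangle\ne0$.

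\begin{lemma}
\label{lem-nodal}
Let $(w,c)$ be a solitary wave with $n(A)=1$. Every odd element of $\ker A$ is a multiple of $v$. Every real even $\rho\in\ker A\setminus\{0\}$ satisfies $\langle g,\rho\rangle\neq0$.
\end{lemma}

\begin{proof}
Let $\rho\in\ker A\setminus\{0\}$ be real. By Lemma \ref{lem-decay} and the equation, $\rho\in\cX$. Let $R\in H^1(S)$ be its harmonic extension that vanishes on the bottom. For a component $Q$ of $\{R\ne0\}$ in $\overline S$, the function $R_Q=R\,\mathbf 1_Q$ belongs to $H^1(S)$, and Green's formula gives
$$
\iint_S|\nabla R_Q|^2=\iint_S\nabla R\cdot\nabla R_Q=\int aR_Q^2 .
$$
Suppose that there are at least three components. A nontrivial linear combination $\Psi$ of the functions $R_Q$ for the first two vanishes on an open set, so it is not harmonic. By Dirichlet's principle its trace $\psi$ satisfies
$$
\langle N\psi,\psi\rangle<\iint_S|\nabla\Psi|^2=\int a\psi^2 .
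$$
This gives $n(A)\geq2$. Hence there are at most two components.

It follows that $\rho$ cannot have alternating signs at four successive points of $\R$. Otherwise the first and third points could be joined by a path in one component, and the second and fourth by a path in the other, and these paths would meet.

If $\rho$ is odd and orthogonal to $v$, then it changes sign on $(0,\infty)$. This produces four such points, so the first claim holds.

Let $\rho$ be even. We apply \eqref{plotnikov} to $W=Z+i$. The function $r=d(1+w)+vX$ tends to $c$ exponentially, together with its derivatives, and
$$
Ar=c-j(1+w)=\frac{c^2-1}{c}-\frac{c^2+2}{2c}\,g .
$$
Since $\int N\rho=\int\rho$, we have $\langle Ar,\rho\rangle=\langle r,A\rho\rangle=0$. Suppose that $\langle g,\rho\rangle=0$. As $c>1$, we then get $\int\rho=0$. So $\rho$ changes sign on $(0,\infty)$, and by the above it does so only once, say at $\xi_0$. But $g$ is strictly decreasing in $|\xi|$. Therefore $(g-g(\xi_0))\rho$ has one sign and is not identically zero, while its integral vanishes. This is a contradiction.
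\end{proof}

\subsection{The small-amplitude limit}

Let $\varepsilon^2=1-c^{-2}$ and $\Theta(x)={\rm sech}^2(\sqrt3x/2)$. We use the following consequence of the existence theorem in \cite[Section 5]{PS}. For small $\varepsilon>0$ there are solitary waves, depending continuously on $\varepsilon$ in $H^2$, such that
\begin{equation}
\label{small}
Nw(\xi)=\varepsilon^2\Theta_\varepsilon(\varepsilon\xi), \qquad \Theta_\varepsilon\to\Theta \ \text{ in } H^3\cap L^1 \ \text{ as } \varepsilon\to0 .
\end{equation}
These are the small-amplitude waves of Theorem \ref{thm-branch}.

\begin{lemma}
\label{lem-small}
For small $\varepsilon$, the waves \eqref{small} are nondegenerate and satisfy $n(A)=1$, $E'>0$ and $C'>0$.
\end{lemma}

\begin{proof}
Put $x=\varepsilon\xi$. By \eqref{a-id} and \eqref{small}, $a=1-\varepsilon^2+3\varepsilon^2\Theta(x)+o(\varepsilon^2)$ uniformly, and $\varepsilon^{-2}g\to2\Theta$ in $L^2(dx)$. The reciprocal of $1+\varepsilon^{-2}(\varepsilon\alpha\coth\varepsilon\alpha-1)$ converges to $(1+\alpha^2/3)^{-1}$ uniformly in $\alpha\in\R$. Hence the operators $\varepsilon^{-2}A$ are uniformly bounded below and converge in the norm resolvent sense to
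$$
A_0=-\tfrac13\partial_x^2+1-3\Theta .
$$
The spectrum of this P\"oschl--Teller operator consists of the simple eigenvalues $-\frac54$, $0$, $\frac34$ and the interval $[1,\infty)$. Its kernel is spanned by the odd function $\Theta_x$. Since $Av=0$, it follows that $n(A)=1$ and $\ker A={\rm span}(v)$. It also follows that $\varepsilon^2A^{-1}\to A_0^{-1}$ in norm on even functions.

We have $A_0(\Theta+\frac12x\Theta_x)=-\Theta$, $\int_\R\Theta\,dx=4/\sqrt3$ and $\int_\R\Theta^2dx=8/(3\sqrt3)$. Therefore $P=\cO(\varepsilon^3)$, $M\sim4\varepsilon/\sqrt3$, and by \eqref{rc},
$$
P'=\frac Pc-\langle A^{-1}g,g\rangle\sim3\varepsilon\int_\R\Theta^2dx=\frac{8\varepsilon}{\sqrt3}.
$$
Now \eqref{Cprime} gives $C'\sim4/(\sqrt3\varepsilon)$.
\end{proof}

\begin{remark}
In the same limit, $M'\sim4/(\sqrt3\varepsilon)$ and $E\sim8\varepsilon^3/(3\sqrt3)$. The two coefficients in \eqref{expansion} are then asymptotic to $\pm i\varepsilon/\sqrt3$ and $-2/(3\sqrt3\varepsilon)$. These are the values for the KP-II equation $2\zeta_t+3\zeta\zeta_x+\frac13\zeta_{xxx}+\partial_x^{-1}\zeta_{yy}=0$, obtained by rescaling the formula recalled in \cite{GLP}.
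\end{remark}

\subsection{Continuation to large amplitude}

By Lemmas \ref{lem-wave}(c) and \ref{lem-small}, the small waves extend to an analytic curve of nondegenerate solitary waves on a maximal interval $(1,c_*)$, with $c_*\le2$. Along it, $a$ is continuous in $L^\infty$, the essential spectrum of $A$ is positive, and the kernel has constant dimension. Hence $n(A)=1$ on the whole interval.

\begin{lemma}
\label{lem-end}
We have $P'\to-\infty$ as $c\to c_*$.
\end{lemma}

\begin{proof}
{\em Step 1: bounds.} Fix $c_0\in(1,c_*)$ and let $c\in[c_0,c_*)$. By \eqref{Pbound} and $B'=P$, the function $P/(cB^{2/3})$ is nonincreasing. Thus $(B^{1/3})'$ is bounded, and so are $B$, $P$ and $\|w\|_{L^2}^2\le P/c$.

By Lemma \ref{lem-crest} and $2w=c^2(1-e^{-2\tau})$, the function $\tau$ is bounded in $L^2\cap L^\infty$. Its derivative is bounded in $L^1$ by monotonicity, and in $L^\infty$ by \eqref{a-id}. So $\tau$ and $\theta=N^{-1}\tau_\xi$ are bounded in $H^1$. Iterating \eqref{a-id}, we find that $\tau$, $\theta$ and $w$ are bounded in every $H^m$.

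{\em Step 2: compactness.} Let $c_n\to c_*$ and let $w_n$ be the corresponding waves. Monotonicity gives $w_n(\xi)\le\|w_n\|_{L^2}|\xi|^{-1/2}$. Hence a subsequence converges in $L^4$ to some $w_*$, and by interpolation it converges in $W^{2,4}$. Then $Nw_n$ and $\partial_\xi w_n$ converge in $L^4$, and $w_n$ converges uniformly. So the right side of \eqref{fixed} converges in $L^2$. Since $c_*>1$, we get $w_n\to w_*$ in $L^2$, and thus in every $H^m$.

The limit is not zero, because $B$ is positive and increasing. It satisfies $X_\xi\ge e^{-K}$. Therefore $(w_*,c_*)$ is a solitary wave. With the obvious notation, $a_n\to a_*$ uniformly and $g_n\to g_*$ in $L^2$. It follows that $n(A_*)\le1$, and Lemma \ref{lem-identities} gives $n(A_*)=1$.

{\em Step 3: divergence.} If $(w_*,c_*)$ were nondegenerate, the local curve through it would contain $(w_n,c_n)$ for large $n$. By local uniqueness it would extend our curve beyond $c_*$. So the limit is degenerate, and Lemma \ref{lem-nodal} gives a real even $\rho\in\ker A_*$ with $\langle g_*,\rho\rangle\neq0$.

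Let $\gamma_n<0$ be the negative eigenvalue of $A_n$ and let $\phi_n$ be a real normalized eigenfunction. With a suitable choice of signs, they converge in $\R\times H^1$ to the negative eigenvalue of $A_*$ and its eigenfunction, which is orthogonal to $\rho$. Hence $\rho_n=\rho-\langle\rho,\phi_n\rangle\phi_n\to\rho$ in $H^1$, and $\langle A_n\rho_n,\rho_n\rangle\to0$. The operator $A_n$ is positive definite on the even functions orthogonal to $\phi_n$. The Cauchy--Schwarz inequality on that subspace gives
$$
\langle A_n^{-1}g_n,g_n\rangle\ge\frac{\langle g_n,\phi_n\rangle^2}{\gamma_n}+\frac{\langle g_n,\rho_n\rangle^2}{\langle A_n\rho_n,\rho_n\rangle}\to+\infty .
$$
By \eqref{rc}, $P'(c_n)=P(c_n)/c_n-\langle A_n^{-1}g_n,g_n\rangle\to-\infty$. Every sequence $c_n\to c_*$ has such a subsequence, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-branch}]
By Lemma \ref{lem-small}, $E'$ and $C'$ are positive near $c=1$. By Lemma \ref{lem-end}, \eqref{EB} and \eqref{Cprime}, both tend to $-\infty$ as $c\to c_*$. So $E'$ has a first zero $c_E\in(1,c_*)$, and $C'(c_E)<0$ by Lemma \ref{lem-sign}. Let $c_C$ be the largest zero of $C'$ in $(1,c_E)$. Then $C'<0<E'$ on $(c_C,c_E)$. The statements about instability follow from Theorem \ref{thm-splitting} and Lemma \ref{lem-sign}. The two eigenvalues are complex conjugate because $\cD$ is real for real arguments.
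\end{proof}

\section{Conclusion}
\label{sec-5}

The transverse stability of small solitary gravity waves does not persist up to the wave of maximal energy. Up to the first degenerate wave, the eigenvalues created by translations are damped where the circulation has positive derivative in $c$, and include an unstable one where this derivative is negative. The derivative changes sign strictly before the first critical point of the energy. This proves the ordering predicted in \cite{KT}, and shows that the long-wave threshold on this part of the family is an extremum of the circulation.

Several questions are left open. First, we have not shown that $C'$ has only one zero in $(1,c_*)$, and the argument does not give the numerical value $0.713$. Second, only the spectrum near the origin has been determined. To prove longitudinal stability for $c<c_E$, or stability at all transverse wave numbers while $C'>0$, one must exclude eigenvalues that emerge from other points of the continuous spectrum. Finally, the results are linear, and they do not describe the three-dimensional motion into which the instability develops.

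\end{document}
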